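\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Re{\mathbb R}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title{Superlinear Tverberg numbers for three parts, and a Radon type theorem for unions of convex sets without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct convexity spaces with Radon number at most $d$ containing $\Omega(d^{3/2})$ points that have no Tverberg partition into three parts. Thus, for no fixed number $r\ge3$ of parts is the Tverberg number linear in the Radon number, and the separation assumption in the Tverberg type theorem of Alon and Smorodinsky cannot be removed. We also show that this assumption can be removed, with no loss in the order of the bound, from their Radon type theorem for unions of convex sets.
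\end{abstract}

\section{Introduction}\label{sec:intro}

By Radon's theorem, $k+2$ points in $\Re^k$ can always be split into two sets whose convex hulls meet. By Tverberg's theorem \cite{Tverberg}, $(r-1)(k+1)+1$ points can always be split into $r$ sets whose convex hulls have a common point. An old question asks how much of the second statement is forced by the first. Its natural setting is the following.

\begin{definition}
A \emph{convexity space} is a set $X\neq\emptyset$ with a family $\calC$ of subsets, called \emph{convex}, that contains $\emptyset$ and $X$ and is closed under intersections. The \emph{convex hull} $\CH(Y)$ is the smallest convex set containing $Y$. A partition $P=P_1\cup\dots\cup P_r$ is a \emph{Tverberg partition} if $\bigcap_i\CH(P_i)\ne\emptyset$, and for $r=2$ it is also called a \emph{Radon partition}. The \emph{Tverberg number} $T_r(X)$ is the least $n$ such that every $n$-point subset of $X$ has a Tverberg partition into $r$ parts. The \emph{Radon number} is $T_2(X)$.

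A \emph{halfspace} is a convex set with a convex complement. The space is \emph{separable} if any two disjoint convex sets are separated by a halfspace. It is \emph{weakly separable} if every convex set is separated by a halfspace from every point outside it.
\end{definition}

Throughout the paper $d$ stands for the Radon number, or for an upper bound on it. The partition conjecture of Calder \cite{Calder} and Eckhoff \cite{Eckhoff} asserted that $T_r\le (r-1)(d-1)+1$. Bukh \cite{Bukh} refuted it with spaces in which $d=4$ and $T_r\ge 3r-1$. These exceed the conjectured value only slightly, and attention moved to the \emph{weak Eckhoff conjecture}, which says that $T_r=O(dr)$; see \cite{CHJL,KS}.

This conjecture makes two separate claims: that $T_r$ is linear in $r$, and that it is linear in $d$. P\'alv\"olgyi \cite{Palvolgyi} proved the first, in the form $T_r\le c(d)\,r$. As for the second, Jamison's inequality $T_{r_1r_2}\le T_{r_1}T_{r_2}$ \cite{Jamison} gives $T_3\le T_4\le d^2$, and more generally $T_r\le d^{\lceil\log r\rceil}$. (Logarithms are in base $2$.)

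\begin{problem}\label{prob:linear}
Fix $r\ge3$. Is $T_r=O(d)$ in every convexity space with Radon number $d$?
\end{problem}

For separable spaces the answer is positive. Alon and Smorodinsky \cite{AS} obtained this as a special case of their solution of a problem of Kalai \cite[Problem 6.6]{BK} on unions of convex sets. Call a set \emph{$s$-convex} if it is a union of $s$ convex sets. Let $f_X(s_1,\dots,s_r)$ be the least $n$ such that every $n$-point subset of $X$ has a partition $P_1\cup\dots\cup P_r$ for which $\bigcap_iC_i\neq\emptyset$ whenever each $C_i$ is an $s_i$-convex set containing $P_i$. In particular $f_X(1,\dots,1)=T_r(X)$. It is shown in \cite{AS} that if $X$ is separable, then
\begin{equation}\label{eq:AS}
f_X(s_1,\dots,s_r)=O\bigl(d\,r^2\log r\cdot\sigma\log(\sigma+1)\bigr),\qquad\text{where }\sigma=\prod_{i=1}^r s_i .
\end{equation}
Nearly matching lower bounds in Euclidean space were found by Chen et al.\ \cite{Chen} and by Ge, Shu and Xu \cite{GSX}. For many parts, Keller and Smorodinsky \cite{KS} showed that $T_r=O(d^2r\log r)$ in separable spaces, and Cho, Holmsen, Jung and Liu \cite{CHJL} showed that $T_r=O(rd^2\log d)$ in weakly separable ones. All of these upper bounds rest on the VC-dimension of halfspaces, while a general convexity space may have no nontrivial halfspaces. The following question is raised at the end of \cite{AS}.

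\begin{problem}\label{prob:AS}
Does \eqref{eq:AS} hold in every convexity space?
\end{problem}

We settle both problems. The bound \eqref{eq:AS} holds in general for two parts, and it fails by a power of $d$ as soon as there are three.

\subsection{The main results}

Our main result answers Problem \ref{prob:linear} in the negative.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for every sufficiently large $d$ there is a finite convexity space $X$ with Radon number at most $d$ and
\[
T_3(X)\ge c\,d^{3/2}.
\]
More generally, for every $3\le r\le 2^d$ there is such a space with $T_r(X)\ge c\,r\,d^{3/2}$. These spaces are weakly separable, and their singletons are convex.
\end{theorem}

Hence the weak Eckhoff conjecture fails for each fixed $r\geq3$. By \eqref{eq:AS}, no separable space can exhibit this behavior. The theorem also shows that weak separability is not a substitute for separability in \eqref{eq:AS}. It does not determine the worst case order of $T_3$, which now lies between $d^{3/2}$ and Jamison's $d^2$.

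For two parts the situation is the opposite.

\begin{theorem}\label{thm:radon}
In every convexity space $X$ with Radon number $d$,
\[
f_X(s,t)=O\bigl(dst\log(st+1)\bigr).
\]
\end{theorem}

This is sharp in general, since $f_{\Re^k}(s,s)=\Omega(ks^2\log(s+1))$ for all $k\ge4$ \cite{GSX}. Theorem \ref{thm:radon} is the case $r=2$ of the next result, which shows that the dependence on $\sigma$ in \eqref{eq:AS} never requires separation.

\begin{theorem}\label{thm:unions}
For every convexity space $X$, every $r\geq 2$ and all $s_1,\dots,s_r\geq 1$,
\[
f_X(s_1,\dots,s_r)=O\bigl(T_r(X)\,r^2\,\sigma\log(\sigma+1)\bigr).
\]
\end{theorem}

Combined with P\'alv\"olgyi's theorem, this gives $f_X=O_d(r^3\sigma\log(\sigma+1))$ in every space with Radon number $d$.

Here is the idea behind Theorem \ref{thm:main}. The points of $X$ are the subsets of a finite set that contain no member of a list of forbidden sets. This way of building a space from prescribed intersection patterns follows Bukh \cite{Bukh}; see also \cite{CHJL}. To rule out Tverberg partitions of a set of base points, we forbid one set for each of its $3$-colorings. To keep the Radon number small we must forbid more. From any large collection of points with no Radon partition we assemble a new set that lies in one of these points, and we put it on the list as well. The danger is that repeating this step eventually forbids a subset of a base point. We avoid it by making each new set more compressible than the sets it was assembled from, with respect to a code that has a short description. Code length is nonnegative, so the process stops before much damage is done.

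\subsection{Structure}
Section \ref{sec:prelim} collects the tools for the construction, and Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}. Theorems \ref{thm:radon} and \ref{thm:unions} are proved in Section \ref{sec:unions}, which can be read independently. Section \ref{sec:conclusion} lists some open problems.

\section{Preliminaries: shattering, subcubes and reweighting}\label{sec:prelim}

A family $\mathcal S$ of subsets of $[M]$ \emph{shatters} $D\subseteq[M]$ if every subset of $D$ has the form $I\cap D$ with $I\in\mathcal S$. We use the following standard fact (see, e.g., \cite{Matousek}).

\begin{lemma}[Sauer--Shelah--Perles]\label{lem:sauer}
If $1\le N\le M$ and $|\mathcal S|>(eM/N)^N$, then $\mathcal S$ shatters a set of size $N$.
\end{lemma}

\begin{definition}
Let $E$ be a nonempty finite set and let $X$ be a nonempty family of subsets of $E$. The \emph{subcube convexity} on $X$ consists of the sets
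\[
[L,U]=\{x\in X: L\subseteq x\subseteq U\},\qquad L,U\subseteq E .
\]
\end{definition}

This is a convexity space in which singletons are convex, and
\begin{equation}\label{eq:hull}
\CH(Y)=\Bigl[\,\bigcap_{y\in Y}y,\ \bigcup_{y\in Y}y\,\Bigr]\qquad\text{for }\emptyset\ne Y\subseteq X .
\end{equation}
For each $e\in E$, the sets $\{x:e\in x\}$ and $\{x:e\notin x\}$ are complementary halfspaces. Every convex set is an intersection of such halfspaces, so the space is weakly separable.

\begin{lemma}\label{lem:cube}
Suppose that $x_1,\dots,x_M\in X$ are distinct and have no Radon partition in the subcube convexity. Then for all but at most $2|E|+2$ sets $I\subseteq[M]$, the set
\[
y_I=\Bigl(\bigcap_{i\in I}x_i\Bigr)\cup\Bigl(\bigcap_{i\notin I}x_i\Bigr)
\]
does not belong to $X$.
\end{lemma}

\begin{proof}
Discard $\emptyset$, $[M]$, the sets $\{i:e\in x_i\}$ for $e\in E$, and their complements. Let $I$ be any other set. An element that lies in all $x_i$ with $i\in I$ also lies in some $x_i$ with $i\notin I$, and vice versa. So if $y_I$ were in $X$, then by \eqref{eq:hull} it would lie in both $\CH(\{x_i:i\in I\})$ and $\CH(\{x_i:i\notin I\})$.
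\end{proof}

Next we describe the codes. Let $Q$ be a field with $q$ elements, and fix a bijection $\iota:Q\to\{1/q,2/q,\dots,1\}$. A \emph{seed} is a pair $a=(a',a'')\in Q^2$. For $\tau\in Q$ put $u_a(\tau)=\iota(a'\tau+a'')$. When $a$ is uniformly random, the $q$ variables $u_a(\tau)$ are uniformly distributed and pairwise independent, as in \cite{CW}. Given a strictly positive probability distribution $w$ on $Q$, define another one by
\[
w^a(\tau)=\frac{w(\tau)\,u_a(\tau)^{-1/2}}{Z_a},\qquad Z_a=\sum_{\tau\in Q}w(\tau)\,u_a(\tau)^{-1/2}.
\]
We think of $\log(1/w(\tau))$ as the length of a codeword for $\tau$. The next lemma says that if $\tau$ may be chosen from the support of a distribution $\pi$, then a random reweighting saves a constant fraction of the entropy $H(\pi)=\sum_\tau\pi(\tau)\log(1/\pi(\tau))$, even with a penalty for choosing an unlikely $\tau$. It is a pairwise independent version of the familiar Gumbel-max trick; a similar selection rule is used for compression in \cite{LEG}.

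\begin{lemma}\label{lem:reweight}
Let $w$ and $\pi$ be probability distributions on $Q$, with $w$ strictly positive. For a uniformly random seed $a$,
\[
\Ex_a\ \min_{\tau:\,\pi(\tau)>0}\Bigl(\log\frac1{w^a(\tau)}+\frac14\log\frac1{\pi(\tau)}\Bigr)
\ \le\ \Ex_{\tau\sim\pi}\log\frac1{w(\tau)}-\frac14H(\pi)+3 .
\]
\end{lemma}

\begin{proof}
In this proof $\tau$ ranges over the support of $\pi$. Put
\[
v(\tau)=w(\tau)^2\pi(\tau)^{1/2},\qquad V=\sum_\tau v(\tau),\qquad R_a=\max_\tau\frac{v(\tau)}{V\,u_a(\tau)} .
\]
The minimum in the statement equals $\log Z_a-\frac12\log V+\frac12\log(1/R_a)$. We bound the three terms separately.

First, $\Ex Z_a=\frac1q\sum_{j=1}^q\sqrt{q/j}\le2$, so $\Ex\log Z_a\le1$. Second, by the concavity of the logarithm,
\[
\log V\ge\Ex_{\tau\sim\pi}\log\frac{v(\tau)}{\pi(\tau)}=-2\,\Ex_{\tau\sim\pi}\log\frac1{w(\tau)}+\frac12H(\pi).
\]

Third, let $k\ge1$ be an integer and let $Y$ be the number of $\tau$ with $u_a(\tau)\le2^kv(\tau)/V$. Then $R_a<2^{-k}$ exactly when $Y=0$. This is impossible if $2^kv(\tau)/V\ge1$ for some $\tau$. Otherwise each $\tau$ is counted with probability at least $2^kv(\tau)/V-1/q$, and so $\Ex Y\ge2^k-1$. Pairwise independence gives $\operatorname{Var}Y\le\Ex Y$, and by Chebyshev's inequality $\Pr[Y=0]\le1/(2^k-1)\le2^{1-k}$. Therefore
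\[
\Ex\log\frac1{R_a}\le\sum_{k\ge0}\Pr\Bigl[\log\frac1{R_a}>k\Bigr]\le1+\sum_{k\ge1}2^{1-k}=3 .
\]
Adding the three estimates proves the lemma, since $1+3/2\le3$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $d$ be sufficiently large and let $3\le r\le2^d$. Put
\[
m=\bigl\lfloor\sqrt{d/80}\bigr\rfloor,\qquad h=m^2,\qquad q=2^m,\qquad \ell=\lfloor m/4\rfloor .
\]
Let $Q$ be the field with $q$ elements. We call its elements \emph{patterns}. Let $F$ be a set of size $\lfloor r/3\rfloor\ell$. We will construct a space with Radon number at most $80h\le d$ that contains $h|F|=\Omega(rd^{3/2})$ points with no Tverberg partition into $r$ parts.

\subsection{The construction}

The patterns serve as names for $3$-colorings of $F$.

\begin{lemma}\label{lem:colorings}
There are colorings $\chi_\tau:F\to[3]$, one for each $\tau\in Q$, such that every $3$-coloring of at most $\ell$ elements of $F$ extends to one of them.
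\end{lemma}

For $r=3$ this is immediate, as $F$ has only $3^\ell\le q$ colorings.

\begin{proof}
Choose the $\chi_\tau$ independently and uniformly at random. Since $3^\ell\le2^{m/2}$, a given partial coloring extends to none of them with probability at most $(1-3^{-\ell})^q\le\exp(-2^{m/2})$. The number of partial colorings is at most $(3|F|+1)^\ell$, which is $\exp(O(m^3))$ because $r\le2^d$ and $d=O(m^2)$. The union bound completes the proof.
\end{proof}

The ground set of our cube is
\[
E=[h]\times Q\times[3].
\]
We call an index $b\in[h]$ a \emph{block}, and a pair $(b,c)\in[h]\times[3]$ a \emph{position}.

\begin{definition}
A \emph{configuration} is a set of the form
\[
K=\{(b,\tau_{b,c},c): b\in[h],\ c\in[3]\}\subseteq E
\]
such that for every block $b$, at least two of the patterns $\tau_{b,1},\tau_{b,2},\tau_{b,3}$ are equal. Thus $K$ has one element in each of the $3h$ positions.
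\end{definition}

For a finite sequence $\ba$ of seeds, let $|\ba|$ be its length and define a distribution $w_\ba$ on $Q$ recursively. The empty sequence gives the uniform distribution, and appending a seed $a$ to $\ba$ gives $w_{\ba a}=(w_\ba)^a$.

\begin{definition}
A \emph{marking} of a configuration $K$ is a pair $(B,\ba)$, where $\ba$ is a sequence of seeds and $B\subseteq[h]$ is a set such that in every block $b\notin B$ all three patterns of $K$ are equal. Denote this common pattern by $\tau_b$, and put
\[
\cost(K,B,\ba)=\sum_{b\notin B}\log\frac1{w_\ba(\tau_b)}+h\bigl(|B|+|\ba|\bigr).
\]
The configuration $K$ is \emph{forbidden} if it has a marking of cost at most $mh$.
\end{definition}

Let $X$ be the family of all subsets of $E$ that contain no forbidden configuration, equipped with the subcube convexity. By Section \ref{sec:prelim}, it is weakly separable and its singletons are convex.

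\subsection{A large set with no Tverberg partition}

For $b\in[h]$ and $f\in F$ define
\[
p_{b,f}=\{(b',\tau,c)\in E:\ b'\ne b\ \text{ or }\ \chi_\tau(f)=c\}.
\]
This set does not contain both $(b,\tau,c)$ and $(b,\tau,c')$ for any $\tau$ and $c\ne c'$. Hence it contains no configuration at all, and $p_{b,f}\in X$. The sets $p_{b,f}$ are distinct: the block $b$ is the only one in which elements are missing, and any two elements of $F$ get different colors under some $\chi_\tau$. Let $P$ be the set of these $h|F|$ points.

\begin{lemma}\label{lem:notverberg}
The set $P$ has no Tverberg partition into $r$ parts.
\end{lemma}

\begin{proof}
Suppose that $P=P_1\cup\dots\cup P_r$ is a partition and $x\in\bigcap_i\CH(P_i)$. All the parts are then nonempty, and by \eqref{eq:hull}, $x\supseteq\bigcap_{p\in P_i}p$ for every $i$.

Fix a block $b$. Among $\lfloor r/3\rfloor$ disjoint triples of parts there is a triple $P_{i_1},P_{i_2},P_{i_3}$ whose union contains at most $\ell$ of the points $p_{b,f}$, $f\in F$. By Lemma \ref{lem:colorings} there is a pattern $\tau_b$ with $\chi_{\tau_b}(f)=c$ whenever $p_{b,f}\in P_{i_c}$. Then $(b,\tau_b,c)$ belongs to every point of $P_{i_c}$, and hence to $x$, for $c=1,2,3$.

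Thus $x$ contains the configuration $\{(b,\tau_b,c):b\in[h],\,c\in[3]\}$. Marked with $B=\emptyset$ and the empty sequence of seeds, this configuration has cost $h\log q=mh$. It is therefore forbidden, contradicting $x\in X$.
\end{proof}

\subsection{The Radon number}

\begin{lemma}\label{lem:radon}
The Radon number of $X$ is at most $80h$.
\end{lemma}

\begin{proof}
Put $M=80h$ and $N=16h$. Suppose that $x_1,\dots,x_M\in X$ are distinct and have no Radon partition. We will find a forbidden configuration inside one of them, which is a contradiction.

\medskip\noindent\emph{Step 1: many configurations with the same record.}
We have $2|E|+2=6hq+2\le2^{M-1}$. So by Lemma \ref{lem:cube} there are at least $2^{M-1}$ sets $I\subseteq[M]$ for which $y_I$ contains a forbidden configuration. For each such $I$ choose one, together with a marking $(B,\ba)$ of cost at most $mh$. Call a position \emph{inner} if the element of the configuration in this position lies in $\bigcap_{i\in I}x_i$. Call it \emph{outer} otherwise, in which case the element lies in $\bigcap_{i\notin I}x_i$. The \emph{record} of $I$ consists of
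\begin{itemize}
\item the sequence $\ba$;
\item the set $B$, and the three patterns of the configuration in each block of $B$;
\item the set of inner positions.
\end{itemize}
All terms in the cost are nonnegative, so $|B|+|\ba|\le m$. The first two items can thus be written as a list of $m$ entries, each of which is blank, a seed, or a block with three patterns. Since $h\le q$, the number of possible records is at most
\[
(1+q^2+hq^3)^m\cdot2^{3h}\le q^{5m}\cdot2^{3h}=2^{8h}.
\]
Hence some record is shared by at least $2^{72h-1}$ sets $I$. This exceeds $(eM/N)^N=(5e)^{16h}$, which is less than $2^{64h}$. By Lemma \ref{lem:sauer} these sets shatter some $D\subseteq[M]$ with $|D|=N$.

From now on $\ba$, $B$ and the inner and outer positions are those of this record. For each $J\subseteq D$ choose a set $I$ with this record and with $I\cap D=J$, and let $K_J$ be its configuration. The configurations $K_J$ agree in the blocks of $B$. For $b\notin B$ let $\tau_b(J)$ be the pattern of $K_J$ in block $b$. For all $i\in D$ and $J\subseteq D$ we have:
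\begin{equation}\label{eq:sides}
\begin{aligned}
&\text{if $i\in J$, then $x_i$ contains the elements of $K_J$ in the inner positions;}\\
&\text{if $i\notin J$, then $x_i$ contains the elements of $K_J$ in the outer positions.}
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 2: the patterns have large entropy.}
If $K_J=K_{J'}$ with $J\ne J'$, take $i$ in exactly one of $J,J'$. By \eqref{eq:sides}, $x_i$ contains all of $K_J$, which is impossible. So the map $J\mapsto(\tau_b(J))_{b\notin B}$ is injective. Let $\pi_b$ be the distribution of $\tau_b(J)$ when $J$ is a uniformly random subset of $D$. By the subadditivity of entropy,
\begin{equation}\label{eq:entropy}
\sum_{b\notin B}H(\pi_b)\ge N=16h .
\end{equation}
Averaging the inequality $\cost(K_J,B,\ba)\le mh$ over $J$ gives
\begin{equation}\label{eq:average}
\sum_{b\notin B}\Ex_{\tau\sim\pi_b}\log\frac1{w_\ba(\tau)}+h\bigl(|B|+|\ba|\bigr)\le mh .
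\end{equation}

\medskip\noindent\emph{Step 3: one new seed for all the blocks.}
Apply Lemma \ref{lem:reweight} to $w_\ba$ and $\pi_b$, and sum over $b\notin B$. By linearity of expectation there are a single seed $a$ and patterns $\tau_b^*$ with $\pi_b(\tau_b^*)>0$ such that
\[
\sum_{b\notin B}\Bigl(\log\frac1{w_{\ba a}(\tau_b^*)}+\frac14\log\frac1{\pi_b(\tau_b^*)}\Bigr)
\le\sum_{b\notin B}\Bigl(\Ex_{\tau\sim\pi_b}\log\frac1{w_\ba(\tau)}-\frac14H(\pi_b)+3\Bigr).
\]
By \eqref{eq:entropy}, the last two terms on the right contribute at most $-4h+3h=-h$ in total. Together with \eqref{eq:average} this yields
\begin{equation}\label{eq:gain}
\sum_{b\notin B}\log\frac1{w_{\ba a}(\tau_b^*)}+\frac14\sum_{b\notin B}\log\frac1{\pi_b(\tau_b^*)}+h\bigl(|B|+|\ba|+1\bigr)\le mh .
\end{equation}

\medskip\noindent\emph{Step 4: choosing a point.}
Say that a block $b\notin B$ \emph{determines} an index $i\in D$ if the sets $J$ with $\tau_b(J)=\tau_b^*$ either all contain $i$ or all avoid $i$. If $b$ determines $\beta$ indices, then $\pi_b(\tau_b^*)\le2^{-\beta}$. By averaging over $D$, there is an index $i\in D$ such that the set $B'$ of blocks that determine $i$ satisfies
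\[
|B'|\le\frac1N\sum_{b\notin B}\log\frac1{\pi_b(\tau_b^*)} .
\]
As $N\ge4h$, it follows that
\begin{equation}\label{eq:damage}
h|B'|\le\frac14\sum_{b\notin B}\log\frac1{\pi_b(\tau_b^*)} .
\end{equation}

\medskip\noindent\emph{Step 5: a forbidden configuration inside $x_i$.}
We define a configuration $K^*$ block by block.
\begin{itemize}
\item In a block $b\notin B\cup B'$, use the pattern $\tau_b^*$ in all three positions. Since $b$ does not determine $i$, this pattern equals $\tau_b(J)$ for some $J$ containing $i$ and also for some $J$ avoiding $i$. By \eqref{eq:sides}, all three elements lie in $x_i$.
\item In a block $b\in B$, use the three elements that all the $K_J$ have in this block. They belong to both $K_D$ and $K_\emptyset$, so they lie in $x_i$ by \eqref{eq:sides}.
\item In a block $b\in B'$, use $\tau_b(D)$ in the inner positions and $\tau_b(\emptyset)$ in the outer positions. These elements lie in $x_i$ by \eqref{eq:sides}. Two of the three positions are of the same kind, so two of the three patterns are equal.
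\end{itemize}
Thus $K^*$ is a configuration contained in $x_i$, and $(B\cup B',\ba a)$ is a marking of it. Its cost is
\[
\sum_{b\notin B\cup B'}\log\frac1{w_{\ba a}(\tau_b^*)}+h|B'|+h\bigl(|B|+|\ba|+1\bigr),
\]
which is at most $mh$ by \eqref{eq:gain} and \eqref{eq:damage}. So $K^*$ is forbidden, contradicting $x_i\in X$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:radon}, the Radon number of $X$ is at most $80m^2\le d$. By Lemma \ref{lem:notverberg},
\[
T_r(X)>|P|=m^2\lfloor m/4\rfloor\lfloor r/3\rfloor\ge c\,r\,d^{3/2}
\]
for a suitable absolute constant $c>0$.
\end{proof}

\section{Unions of convex sets without separation}\label{sec:unions}

In this section we prove Theorem \ref{thm:unions}, and with it Theorem \ref{thm:radon}. We end with a count of colorings in the spirit of \cite{AS}, but the role of separating halfspaces is played by the one-inclusion prediction rule of Haussler, Littlestone and Warmuth \cite{HLW}. That this rule also applies to partially defined functions is known from \cite{Long,AHHM}, and versions that predict a list of labels appear in \cite{CP}. We prove what we need.

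Let $S$ be a finite set. A \emph{line} in $[r]^S$ is a set of $r$ colorings that differ only at one point of $S$, the \emph{direction} of the line. A family $V\subseteq[r]^S$ \emph{shatters} $S'\subseteq S$ if all $r^{|S'|}$ colorings of $S'$ are restrictions of members of $V$.

\begin{lemma}\label{lem:lines}
Let $T\ge1$. If $V\subseteq[r]^S$ shatters no set of size $T$, then it contains at most $(T-1)|V|$ lines.
\end{lemma}

\begin{proof}
Let $\lambda(V)$ be the number of lines contained in $V$. We use induction on $|S|$, the case $S=\emptyset$ being trivial. Fix $p\in S$. For $j\in[r]$ let $V_j$ be the set of colorings of $S\setminus\{p\}$ that have at least $j$ extensions in $V$, so that $|V|=\sum_j|V_j|$.

There are $|V_r|$ lines of $V$ in direction $p$. Every other line of $V$ restricts to a line on $S\setminus\{p\}$, and if $j$ of them have the same restriction, then this restriction is contained in $V_j$. Hence $\lambda(V)\le|V_r|+\sum_j\lambda(V_j)$. No $V_j$ shatters a set of size $T$, and $V_r$ shatters no set of size $T-1$. (For $T=1$ this means that $V_r$ is empty.) By induction,
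\[
\lambda(V)\le|V_r|+(T-1)\sum_{j<r}|V_j|+(T-2)|V_r|=(T-1)|V| .\qedhere
\]
\end{proof}

Now let $P$ be a finite subset of a convexity space $X$, and assume that $T=T_r(X)$ is finite. For $S\subseteq P$, let $V(S)$ be the family of all colorings $\chi:S\to[r]$ with $\bigcap_c\CH(\chi^{-1}(c))=\emptyset$. The restriction of a member of $V(S)$ to a subset $S'$ belongs to $V(S')$. By the definition of $T$, it follows that $V(S)$ shatters no set of size $T$.

The next lemma provides a rule that names a color which a new point is unlikely to have.

\begin{lemma}\label{lem:predict}
There is a function $\phi$ that assigns a color $\phi(\psi,p)\in[r]$ to every coloring $\psi$ of a subset of $P$ and every $p\in P$ outside this subset, with the following property. For every $S\subseteq P$ and $\chi\in V(S)$, at most $T-1$ points $p\in S$ satisfy $\phi(\chi|_{S\setminus\{p\}},p)=\chi(p)$.
\end{lemma}

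\begin{proof}
Fix $S\subseteq P$. By Lemma \ref{lem:lines}, the union of any $k$ lines contained in $V(S)$ has at least $k/(T-1)$ members. By Hall's theorem, we can assign each line contained in $V(S)$ to one of its members so that no member receives more than $T-1$ lines.

Let $p\in S$ and let $\psi$ be a coloring of $S\setminus\{p\}$. Its $r$ extensions to $S$ form a line. If one of them is not in $V(S)$, let $\phi(\psi,p)$ be the color of $p$ in such an extension. Otherwise let $\phi(\psi,p)$ be the color of $p$ in the member to which the line is assigned. For $\chi\in V(S)$, the equality in the lemma then holds only if the line through $\chi$ in direction $p$ is assigned to $\chi$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:unions}]
Put $n=|P|$ and $k=4rT\sigma$. Suppose that $n>k$ and that no partition of $P$ has the property in the definition of $f_X(s_1,\dots,s_r)$. We bound $n$ from above.

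Fix a coloring $\chi:P\to[r]$. There are convex sets $C_{c,j}$, for $c\in[r]$ and $j\in[s_c]$, such that $\chi^{-1}(c)\subseteq\bigcup_jC_{c,j}$ for every $c$ and $\bigcap_c\bigcup_jC_{c,j}=\emptyset$. Give each $p\in P$ a \emph{label} $(\chi(p),\alpha(p))$ with $p\in C_{\chi(p),\alpha(p)}$. For each of the $\sigma$ vectors $\bj=(j_1,\dots,j_r)\in\prod_c[s_c]$ put
\[
P_\bj=\{p\in P:\alpha(p)=j_{\chi(p)}\}.
\]
Since $\bigcap_cC_{c,j_c}=\emptyset$, the restriction of $\chi$ to any $S\subseteq P_\bj$ belongs to $V(S)$.

Let $S\subseteq P$ have size $k$ and let $p\in P\setminus S$. Write $\phi_\bj=\phi(\chi|_{S\cap P_\bj},p)$. Say that a label $(c,j)$ is \emph{excluded} if $\phi_\bj=c$ for some $\bj$ with $j_c=j$. There is a color all of whose labels are excluded. Indeed, otherwise we could choose a non-excluded label $(c,j_c)$ for each $c$, and the resulting vector $\bj$ would exclude one of these labels. Let $g_S(p)$ be the smallest such color. Note that the function $g_S$ depends only on $S$ and on the labels of its points.

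If $g_S(p)=\chi(p)$, then the label of $p$ is excluded, so there is a vector $\bj$ with $p\in P_\bj$ and $\phi(\chi|_{S\cap P_\bj},p)=\chi(p)$. Given a set $S^+\subseteq P$ of size $k+1$, apply Lemma \ref{lem:predict} to each of the sets $S^+\cap P_\bj$. We find that at most $(T-1)\sigma$ points $p\in S^+$ satisfy $g_{S^+\setminus\{p\}}(p)=\chi(p)$. Hence, for a uniformly random pair $(S,p)$ with $|S|=k$ and $p\notin S$,
\[
\Pr[g_S(p)=\chi(p)]\le\frac{(T-1)\sigma}{k+1}\le\frac1{4r}.
\]
Call $S$ \emph{good} for $\chi$ if $g_S$ agrees with $\chi$ on at most $(n-k)/(2r)$ points of $P\setminus S$. By Markov's inequality, at least half of the sets $S$ are good for $\chi$.

This holds for every $\chi$, so some set $S$ is good for at least half of the $r^n$ colorings. On the other hand, there are $(s_1+\dots+s_r)^k\le(r\sigma)^k$ ways to label $S$, and the labels determine both $\chi|_S$ and $g_S$. By Chernoff's bound, at most $r^{n-k}e^{-(n-k)/(8r)}$ colorings of $P\setminus S$ agree with a given function on at most $(n-k)/(2r)$ points. Thus
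\[
\tfrac12r^n\le(r\sigma)^k\,r^{n-k}\,e^{-(n-k)/(8r)},
\]
and so $n\le k+8r(\ln2+k\ln\sigma)=O\bigl(Tr^2\sigma\log(\sigma+1)\bigr)$, as required.
\end{proof}

\begin{remark}
The proof uses only two facts: the families $V(S)$ are closed under restriction, and they shatter no set of size $T$. It therefore applies to other Radon and Tverberg type statements as well. For example, the topological Radon theorem \cite{BB} gives the following, for an absolute constant $C$. Take any continuous map from a simplex with at least $Ckst\log(st+1)$ vertices to $\Re^k$. Then the vertices can be colored red and blue so that, whenever the red vertices are covered by $s$ red faces and the blue vertices by $t$ blue faces, the images of one of these red faces and one of these blue faces intersect.
\end{remark}

\section{Concluding remarks and open problems}\label{sec:conclusion}

We have shown that separation is irrelevant to the order of growth in Kalai's problem for two parts, and that for three parts it changes the dependence on the Radon number by a polynomial factor. The main remaining question is the size of this factor.

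\begin{problem}
What is the largest possible order of $T_3$ in a convexity space with Radon number $d$? Is it $d^{3/2}$, or $d^2$, or something in between?
\end{problem}

The exponent $3/2$ comes from Step 1 in the proof of Lemma \ref{lem:radon}. A record has about $m$ entries of about $m$ bits each, and it must fit into $O(d)$ bits. Both the seeds and the blocks in $B$ contribute this much, so an improvement along the same lines would have to handle both more economically.

It would also be interesting to know whether the exponent of $d$ in the worst case value of $T_r$ is the same for all fixed $r\ge3$. Finally, our spaces have many points, since they consist of subsets of a set of size $2^{\Theta(\sqrt d)}$. We do not know whether a polynomial gap between $T_2$ and $T_3$ occurs in spaces of size polynomial in $d$, or in convexity spaces that arise from graphs or from geometry.

\end{document}
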